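\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\haut}{\mathrm{haut}}
\newcommand{\cro}{\mathrm{cr}\,}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\G}{\mathrm G}
\newcommand{\Sy}{\mathfrak S}

\newtheorem{thi}{Theorem}
\newtheorem{coi}[thi]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{nota}[theo]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\title{Stable homology of the automorphism groups of free products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P=G_1*\cdots*G_k*F_n$, where the $G_j$ are non-trivial, freely indecomposable and not infinite cyclic. We show that, for $n\geq 2i+1$, the group $H_i(\Aut(P))$ is the $i$-th homology group of $B\Aut(F_n)\times B\haut(BG_1\sqcup\dots\sqcup BG_k)$. Together with Galatius's theorem, this determines the stable homology of $\Aut(G*F_n)$ for every finitely generated group $G$, and the algebraic $K$-theory of finitely generated groups under free product. The main step holds for an arbitrary group $G$: in the same range, the automorphisms of $G*F_n$ that fix $G$ pointwise have the homology of $\Aut(F_n)$. We prove it by showing that this homology is a polynomial functor of $G$ on free groups, and then that its cross effects vanish.
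\end{abstract}

\section*{Introduction}

Let $G$ be a finitely generated group and $F_n$ the free group of rank $n$. Our problem is to determine the integral homology groups
$$H_i(\Aut(G*F_n))$$
when $n$ is large compared with $i$.

\smallskip\noindent
For trivial $G$, these groups stabilize by work of Hatcher, Vogtmann and Wahl \cite{Hat,HV}. Galatius \cite{Gal} identified them: the inclusion of the symmetric group $\Sy_n$ in $\Aut(F_n)$ induces an isomorphism on $H_i$ for $n\geq 2i+2$.

\smallskip\noindent
Hatcher and Wahl \cite{HW1,HW2} proved stability for many free products of $3$-manifold groups; see also \cite{RWW}. They also showed that the stable homology of the corresponding mapping class groups does not change when one adds a ball or a solid torus as a connected summand. This settles the case of the automorphism groups of free groups with boundaries. For free products with no infinite cyclic factor, Collinet, Djament and Griffin \cite{CDG} proved stability, and Griffin \cite{Gri} computed the homology from that of the factors and their automorphism groups. To our knowledge, the stable homology has remained undetermined for a general $G$.

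\medskip
We write $\haut(X)$ for the monoid of unpointed homotopy self-equivalences of a space $X$. For a group $K$, the space $B\haut(BK)$ has fundamental group $\Out(K)$, its second homotopy group is the centre of $K$, and its higher homotopy groups vanish. We prove the following.

\begin{thi}\label{t1}
Let $G_1,\dots,G_k$ be non-trivial, freely indecomposable groups, none of them infinite cyclic. Put $P=G_1*\cdots*G_k*F_n$ and $X=BG_1\sqcup\dots\sqcup BG_k$. There is a natural map
$$B\Aut(P)\longrightarrow B\Aut(F_n)\times B\haut(X)$$
which induces an isomorphism on $H_i$ for $n\geq 2i+1$. Hence
$$H_i(\Aut(P))\simeq H_i\big(B\Sy_\infty\times B\haut(X)\big)\qquad\text{for }n\geq 2i+2 .$$
If $k\geq 1$ and $n\geq 1$, then $\Aut(P)\to\Out(P)$ induces an isomorphism on $H_i$ for $n\geq 2i$.
\end{thi}

By Grushko's theorem, every finitely generated group has such a decomposition, so this solves the problem. Theorem~\ref{t1} is deduced from a statement that needs no hypothesis on the factors.

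\medskip\noindent
Let $\G=(G_e)_{e\in E}$ be a finite non-empty family of groups, some of which may be trivial, and choose $o\in E$. Put $P_n(\G)=(*_{e\in E}G_e)*F_n$. Let $A_n(\G)$ be the group of pairs $(\varphi,(u_e)_{e\neq o})$, with $\varphi\in\Aut(P_n(\G))$ and $u_e\in P_n(\G)$, such that $\varphi$ is the identity on $G_o$ and $\varphi(g)=u_e^{-1}gu_e$ for $g\in G_e$, $e\neq o$. The product is
$$(\varphi,(u_e))\,(\varphi',(u'_e))=(\varphi\varphi',(u_e\varphi(u'_e))).$$
For a family with one member $G$, this is the group of automorphisms of $G*F_n$ fixing $G$ pointwise. Killing all the $G_e$ gives a split surjection $\rho:A_n(\G)\to\Aut(F_n)$.

\begin{thi}\label{t2}
For every finite non-empty family of groups $\G$, the map $\rho:A_n(\G)\to\Aut(F_n)$ induces an isomorphism on $H_i$ for $n\geq 2i+1$.
\end{thi}

When every $G_e$ is trivial or infinite cyclic, this is known for $n\geq 2i+4$ by \cite{HV,HW1,HW2}. The proof below does not use those results.

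\medskip
Here is an outline. We borrow the central idea of \cite{CDG}: a contractible complex whose stabilizers are built from powers of the factors makes homology a \emph{polynomial functor}, which can then be studied through its cross effects. In \cite{CDG} the variable is the set of factors. Here there are two variables: the set of trivial members of the family, and a basis of one member, assumed free.

\smallskip\noindent
In section~\ref{s1} we show that all non-constant cross effects vanish in a range. A spectral sequence shows that stabilization in $n$ is surjective on a cross effect for the first variable, and injective for the second. On the other hand, conjugation by a single transvection shows that stabilization is zero on it as soon as the next cross effect vanishes. Polynomiality provides the start of a descending induction. A simplicial resolution then takes us from free groups to all groups.

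\smallskip\noindent
Three properties of the groups $A_n(\G)$ are assumed in that section. They are proved in section~\ref{s2}, from the contractibility of the outer space of a free product, due to Guirardel and Levitt \cite{GL}. We then identify the homotopy fibre of $B\Aut(P)\to B\haut(X)$ as a space $BA_n(\G)$, which gives Theorem~\ref{t1}.

\medskip
Write $Q(Y_+)=\Omega^\infty\Sigma^\infty(Y_+)$, and $Q_0(Y_+)$ for the component of its base point. Let $\mathcal I$ be the set of isomorphism classes of finitely generated, non-trivial, freely indecomposable groups other than $\Z$. For $I\subset\mathcal I$, put $Y_I=\mathrm{pt}\sqcup\bigsqcup_{K\in I}B\haut(BK)$.

\begin{coi}\label{c3}
\begin{enumerate}
\item Let $G$ be a finitely generated group with a free factor $\Z$, and let $I\subset\mathcal I$ be the set of classes of its other indecomposable factors. Then $H_i(\Aut(G^{*n}))\simeq H_i(Q_0((Y_I)_+))$ for $n\geq 2i+2$.
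\item The group completion of the groupoid of finitely generated groups, with the free product as symmetric monoidal structure, is the infinite loop space $Q((Y_{\mathcal I})_+)$.
\end{enumerate}
\end{coi}

\noindent\emph{Note.}
The map $B\Aut(P)\to B\haut(X)$ and the description of its fibre by graphs are group-theoretic counterparts of the prime decomposition fibre sequence for $3$-manifolds, proposed by Hatcher and constructed by Boyd, Bregman and Steinebrunner \cite{BBS}. Graphs attached to a space also appear in Bianchi's work \cite{Bia}. The complex of cuts used below is an algebraic version of Hatcher's complex of non-separating sphere systems \cite{Hat}. Our use of transvections is in the spirit of the vanishing arguments for polynomial coefficients of Scorichenko and of Djament--Vespa; see \cite{DV,Dja}.

\section{Cross effects and homological vanishing}\label{s1}

\begin{nota}
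Homology has integer coefficients unless stated otherwise. We write $\Theta$ for the category of finite sets and partially defined injections, and $F_M$ for the free group on a set $M$. The assignment $M\mapsto F_M$ is a functor on $\Theta$: a generator on which a morphism is undefined is sent to $1$. Arrows inside a groupoid are composed from left to right, like paths. Maps are composed in the usual order.
\end{nota}

\subsection{Cross effects}

\begin{rem}
The definitions of this paragraph go back to Eilenberg and Mac Lane \cite{EML}. We follow \cite[\S1.1]{CDG}, but do not require functors to vanish on the empty set.
\end{rem}

Let $T:\Theta\to\mathbf{Ab}$ be a functor. For $s\in M$, let $r_s:M\to M-\{s\}$ be the partial identity. We put
$$\cro T(M)=\bigcap_{s\in M}\ker\big(r_{s*}:T(M)\to T(M-\{s\})\big).$$
We call $T$ \emph{polynomial of degree at most $d$} if $\cro T(M)=0$ whenever $|M|>d$.

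Given $w\in M$ and $a\notin M$, we write $\iota:M\to M\sqcup\{a\}$ for the inclusion, and $\iota':M\to M\sqcup\{a\}$ for the injection that sends $w$ to $a$ and fixes the other elements.

\begin{lm}\label{cr}
\begin{enumerate}
\item The inclusions induce an isomorphism $\bigoplus_{N\subset M}\cro T(N)\simeq T(M)$, natural in $T$. In particular, $T\mapsto\cro T(M)$ is exact.
\item Let $z\in\cro T(M)$ and $z'\in T(M\sqcup\{a\})$ satisfy $r_{a*}z'=z$, $r_{w*}z'=r_{w*}\iota'_*z$, and $r_{s*}z'=0$ for $s\in M-\{w\}$. Then $z'-\iota_*z-\iota'_*z$ lies in $\cro T(M\sqcup\{a\})$.
\end{enumerate}
\end{lm}

\begin{proof}
For $s\in M$, let $\epsilon_s$ be the idempotent of $T(M)$ induced by $M\to M-\{s\}\to M$. These idempotents commute, and the image of $\prod_{s\in N}(1-\epsilon_s)\prod_{s\notin N}\epsilon_s$ is a copy of $\cro T(N)$. This gives the first point.

For the second, $r_a\iota$ is the identity, while $r_a\iota'$ and $r_w\iota$ factor through $r_w$. For $s\in M-\{w\}$, both $r_s\iota$ and $r_s\iota'$ factor through $r_s$. So $r_{a*}$, $r_{w*}$ and all the $r_{s*}$ kill the element in question.
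\end{proof}

\subsection{Functoriality and the complex of cuts}\label{groups}

Let $\bigsqcup\G$ be the groupoid with object set $E$, vertex groups $G_e$, and no other arrows. Let $\Pi_n(\G)$ be obtained from it by freely adjoining loops $x_1,\dots,x_n$ at $o$ and an arrow $t_e:e\to o$ for each $e\neq o$. The vertex group at $o$ is $P_n(\G)$, where $G_e$ is identified with $t_e^{-1}G_et_e$. Setting $t_e\mapsto t_eu_e$ identifies $A_n(\G)$ with the group of automorphisms of $\Pi_n(\G)$ that are the identity on $\bigsqcup\G$.

Homomorphisms $G_e\to G'_e$ induce, by pushout, a homomorphism $A_n(\G)\to A_n(\G')$. It applies the given maps to the letters of the words which define an automorphism. The functor $A_n$ commutes with filtered colimits, since an automorphism and its inverse are given by finitely many words subject to finitely many relations.

Freely adjoining to $\bigsqcup\G$ the edges of any connected graph of rank $n$ with vertex set $E$ gives a groupoid isomorphic to $\Pi_n(\G)$, naturally in $\G$. So the functor $A_n$ does not depend on $o$, up to isomorphism. We write $\sigma:A_{n-1}(\G)\to A_n(\G)$ for extension by $x_n\mapsto x_n$.

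We shall use two kinds of variation of the family.
\begin{itemize}
\item For a finite set $M$, let $\G\sqcup M$ be the family $\G$ enlarged by trivial groups indexed by $M$. Then
$$A_n(\G\sqcup M)=P_n(\G)^M\rtimes A_n(\G),$$
and this is a functor of $M\in\Theta$.
\item When $E$, $o$ and the $G_e$ with $e\neq o$ are fixed, we write $A_n\langle K\rangle$ for the group $A_n(\G)$ with $G_o=K$.
\end{itemize}

For $0\leq p\leq n$, put $Z_p=\{a_1,b_1,\dots,a_p,b_p\}$ and $y_j=x_{n+1-j}$. Define an injective homomorphism
$$\beta_p:A_{n-p}(\G\sqcup Z_p)\to A_n(\G)$$
by sending $((u_z)_{z\in Z_p},\alpha)$ to the automorphism that extends $\alpha$ and maps $y_j$ to $u_{a_j}^{-1}y_ju_{b_j}$ for $j\leq p$. Let $B_p$ be its image; we have $B_p\subset B_{p-1}$. For $1\leq j\leq p$, let $\tau_j\in A_n(\G)$ send $(y_1,\dots,y_p)$ to $(y_1,\dots,\widehat{y_j},\dots,y_p,y_j)$ and fix the other generators. It normalizes $B_p$. We put
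$$C_p=A_n(\G)/B_p,\qquad d_j:C_p\to C_{p-1},\quad \alpha B_p\mapsto\alpha\tau_jB_{p-1}.$$
The $d_j$ satisfy the semi-simplicial identities, because the transposition of $y_{p-1}$ and $y_p$ lies in $B_{p-2}$. Their alternating sum makes $\Z[C_\bullet]$ a complex of $A_n(\G)$-modules, in degrees $0\leq p\leq n$. We call it the \emph{complex of cuts}.

\medskip
The following properties hold for all families and all $n$. They are proved in Propositions~\ref{BC} and~\ref{A}, independently of the rest of this section.
\begin{itemize}
\item[(A)] The complex $\Z[C_\bullet]$ is exact in degrees $p\leq n-1$.
\item[(B)] The functor $M\mapsto H_i(A_n\langle F_M\rangle)$ is polynomial of degree at most $i$.
\item[(C)] If $K_\bullet\to K$ is a weak equivalence from a simplicial group to a discrete group, there is a natural spectral sequence $E^1_{p,q}=H_q(A_n\langle K_p\rangle)\Rightarrow H_{p+q}(A_n\langle K\rangle)$.
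\end{itemize}

By (A) and Shapiro's lemma, the hyperhomology of $A_n(\G)$ with coefficients in $\Z[C_\bullet]$ gives a spectral sequence with
\begin{equation}\label{ss}
E^1_{p,q}=H_q(A_{n-p}(\G\sqcup Z_p))\quad(0\leq p\leq n),\qquad E^\infty_{p,q}=0\quad\text{for }p+q\leq n-1 .
\end{equation}
Up to sign, $d^1:E^1_{1,q}\to E^1_{0,q}$ is induced by $\beta_1$. Likewise $d^1:E^1_{2,q}\to E^1_{1,q}$ is the difference of the maps induced by the inclusion $B_2\subset B_1$ and by its composite with conjugation by the transposition of $y_1$ and $y_2$.

Both kinds of variation of the family commute with the $\beta_p$ and fix the $\tau_j$. So \eqref{ss} is natural for them, and by Lemma~\ref{cr} we may take its cross effects.

\subsection{Vanishing of the cross effects}

Fix $\G$, and let $e_i(M,n)$ be the value at $M$ of the cross effect of $M\mapsto H_i(A_n(\G\sqcup M))$.

\begin{pr}\label{points}
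Assume {\rm (A)}. If $M\neq\varnothing$ and $n\geq 2i+1-|M|$, then $e_i(M,n)=0$. Consequently, for every finite set $M$, the inclusion $A_n(\G)\to A_n(\G\sqcup M)$ induces an isomorphism on $H_i$ for $n\geq 2i$.
\end{pr}

\begin{proof}
Put $P=P_n(\G)$. The cross effect at $M$ of $H_q(P^M)$ is the reduced homology of the smash power $(BP)^{\wedge M}$, which vanishes for $q<|M|$. The Lyndon--Hochschild--Serre spectral sequence of $P^M\rtimes A_n(\G)$ therefore gives $e_i(M,n)=0$ for $|M|>i$ and all $n$.

We now argue by induction on $i$ and, for fixed $i$, by descending induction on $|M|$. Let $1\leq|M|\leq i$ and $n\geq 2i+1-|M|$. In particular $n\geq i+1$.

\smallskip\noindent
\emph{The map $\sigma_*:e_i(M,n-1)\to e_i(M,n)$ is surjective.} Take the cross effect at $M$ of \eqref{ss} for the family $\G\sqcup M$. Its first page is
$$E^1_{p,q}=\bigoplus_{N\subset Z_p}e_q(M\sqcup N,n-p).$$
If $p\geq 2$ and $p+q=i+1$, then $q<i$ and
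$$n-p\geq 2i+1-|M|-p=2q+1-|M|+(p-2),$$
so $E^1_{p,q}=0$. Since $E^\infty_{0,i}=0$, the differential $E^1_{1,i}\to E^1_{0,i}$ is surjective. In its source, the summands with $N\neq\varnothing$ vanish by the descending induction. On the remaining summand it is $\pm\sigma_*$.

\smallskip\noindent
\emph{This map is zero.} Choose $w\in M$ and put $a=a_1$. Let
$$\gamma:A_{n-1}(\G\sqcup M\sqcup\{a\})\to A_n(\G\sqcup M)$$
be the restriction of $\beta_1$ to the subgroup $u_{b_1}=1$. Then $\gamma\iota=\sigma$. Let
$$\delta:A_{n-1}(\G\sqcup M)\to A_{n-1}(\G\sqcup M\sqcup\{a\})$$
be the homomorphism that adds the coordinate $u_a=u_w$. For $\alpha$ in its source, we have
$$\gamma\delta(\alpha):\ x_n\mapsto u_w^{-1}x_n,\ \ t_w\mapsto t_wu_w,\qquad\qquad \gamma\iota'(\alpha):\ x_n\mapsto u_w^{-1}x_n,\ \ t_w\mapsto t_w .$$
The two automorphisms agree on the other generators, whose images do not involve $t_w$. Let $\lambda\in A_n(\G\sqcup M)$ send $t_w$ to $t_wx_n$ and fix the other generators. As $\gamma\delta(\alpha)$ fixes $t_wx_n$, we get $\gamma\delta(\alpha)\circ\lambda=\lambda\circ\gamma\iota'(\alpha)$. Hence $\gamma_*\delta_*=\gamma_*\iota'_*$ in homology.

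Let $z\in e_i(M,n-1)$. Lemma~\ref{cr}(2) applies to $z'=\delta_*z$, and $e_i(M\sqcup\{a\},n-1)=0$ by the descending induction. So $\delta_*z=\iota_*z+\iota'_*z$. Applying $\gamma_*$ gives $\sigma_*z=0$.

\smallskip
Thus $e_i(M,n)=0$. The last assertion follows from Lemma~\ref{cr}(1).
\end{proof}

Now fix $E$, $o$ and the $G_e$ with $e\neq o$. Let $c_i(M,n)$ be the value at $M$ of the cross effect of $M\mapsto H_i(A_n\langle F_M\rangle)$.

\begin{pr}\label{circles}
Assume {\rm (A)} and {\rm (B)}. If $M\neq\varnothing$ and $n\geq 2i+1$, then $c_i(M,n)=0$.
\end{pr}

\begin{proof}
We use induction on $i$, the case $i=0$ being clear. Let $i\geq 1$, $n\geq 2i+1$ and $M\neq\varnothing$.

\smallskip\noindent
\emph{The map $\sigma_*:c_i(M,n)\to c_i(M,n+1)$ is injective.} Take the cross effect at $M$ of \eqref{ss}, in rank $n+1$ and with $G_o=F_M$. By Proposition~\ref{points}, the natural map $c_q(M,n+1-p)\to E^1_{p,q}$ is an isomorphism whenever $n+1-p\geq 2q$.

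If $p\geq 3$ and $p+q=i+2$, then $q<i$ and $n+1-p\geq 2q+p-2\geq 2q+1$. So $E^1_{p,q}=0$. No differential $d^r$ with $r\geq 2$ can then enter or leave position $(1,i)$. Since $i+1\leq n$, we obtain $E^2_{1,i}=E^\infty_{1,i}=0$. In other words, the sequence
$$c_i(M,n-1)\xrightarrow{\ d^1\ }c_i(M,n)\xrightarrow{\ \pm\sigma_*\ }c_i(M,n+1)$$
is exact; here we have used $n-1\geq 2i$ to identify $E^1_{2,i}$ and $E^1_{1,i}$. The first arrow is zero, because the transposition of $x_n$ and $x_{n+1}$ commutes with $A_{n-1}\langle F_M\rangle$.

\smallskip\noindent
\emph{This map is zero if $c_i(M\sqcup\{a\},n)=0$.} Identifying $a$ with $x_{n+1}$ gives an inclusion
$$\gamma:A_n\langle F_{M\sqcup\{a\}}\rangle\to A_{n+1}\langle F_M\rangle$$
with $\gamma\iota=\sigma$. Choose $w\in M$. Let $\psi$ be the automorphism of $F_{M\sqcup\{a\}}$ that sends $a$ to $wa$ and fixes $M$, and put $\delta=\psi\iota'$. Thus $\delta$ sends $w$ to $wa$ and fixes $M-\{w\}$. We use the same letters for the induced maps on the groups $A_n\langle-\rangle$.

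Let $\lambda\in A_{n+1}\langle F_M\rangle$ send $x_{n+1}$ to $wx_{n+1}$ and fix the other generators. By the definition of the functoriality, $\gamma\psi(\alpha)\circ\lambda=\lambda\circ\gamma(\alpha)$ for all $\alpha$. Hence $\gamma_*\delta_*=\gamma_*\iota'_*$. For $z\in c_i(M,n)$, Lemma~\ref{cr}(2) and our assumption give $\delta_*z=\iota_*z+\iota'_*z$. Applying $\gamma_*$ gives $\sigma_*z=0$.

\smallskip
So $c_i(M\sqcup\{a\},n)=0$ implies $c_i(M,n)=0$. By (B) these groups vanish for $|M|>i$, and descending induction on $|M|$ completes the proof.
\end{proof}

\begin{theo}\label{key}
Properties {\rm (A)}, {\rm (B)} and {\rm (C)} imply Theorem~\ref{t2}.
\end{theo}

\begin{proof}
Let $n\geq 2i+1$. The trivial group is naturally a retract of any group $K$, so there is a natural splitting
$$H_q(A_n\langle K\rangle)=H_q(A_n\langle 1\rangle)\oplus R_q(K).$$
Let $q\leq i$. By Proposition~\ref{circles} and Lemma~\ref{cr}(1), $R_q$ vanishes on free groups of finite rank. Passing to filtered colimits, it vanishes on all free groups.

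Any group $K$ has a simplicial resolution $K_\bullet$ by free groups. The spectral sequence (C) has a direct summand $R_q(K_p)\Rightarrow R_{p+q}(K)$, whose rows $q\leq i$ vanish. So $R_i(K)=0$.

Replacing $G_o$ by the trivial group therefore induces an isomorphism on $H_i$. Apply this with each element of $E$ in turn as base point. We find that $A_n(\G)\to F_n^{E-\{o\}}\rtimes\Aut(F_n)$ induces an isomorphism on $H_i$. The projection from the latter group to $\Aut(F_n)$ does so too, by Proposition~\ref{points}.
\end{proof}

\section{Graphs and the homology of automorphism groups of a free product}\label{s2}

Let $\mathcal A_n(\G)$ be the groupoid whose objects are the groupoids under $\bigsqcup\G$ isomorphic to $\Pi_n(\G)$, and whose morphisms are the isomorphisms under $\bigsqcup\G$. It is equivalent to the group $A_n(\G)$. We first describe it, up to weak equivalence, by a category of graphs. Categories are tacitly replaced by small equivalent ones.

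\subsection{The category of graphs}

An \emph{$E$-graph} is a finite connected graph $\Lambda$ whose vertex set contains $E$, and whose other vertices have valence at least $3$. Its rank is its first Betti number. We write $\bar h$ for the reverse of an oriented edge $h$, and $S_e(\Lambda)$ for the set of oriented edges with origin $e\in E$.

A morphism $f:\Lambda\to\Lambda'$ collapses each component of a subforest to a point, identifies the quotient with $\Lambda'$, and is the identity on $E$. In particular each collapsed tree contains at most one element of $E$. Let $\mathcal J_n(E)$ be the category of $E$-graphs of rank $n$.

An edge $h'\in S_e(\Lambda')$ comes from a unique oriented edge $h$ of $\Lambda$. Consider the path which goes from $e$ to the origin of $h$ by the geodesic in the collapsed tree, and then follows $h$. Let $f^\sharp h'\in S_e(\Lambda)$ be its first edge. This makes $S_e$ a contravariant functor. We obtain a functor from $\mathcal J_n(E)$ to groups by setting
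$$D_\G(\Lambda)=\prod_{e\in E}G_e^{S_e(\Lambda)},\qquad (D_\G(f)g)_{h'}=g_{f^\sharp h'} .$$
Let $\mathcal G_n(\G)$ be its Grothendieck construction. The objects are those of $\mathcal J_n(E)$. A morphism is a pair $(f,g)$ with $f:\Lambda\to\Lambda'$ and $g\in D_\G(\Lambda')$. Composition is given by $(f',g')(f,g)=(f'f,\,g'\cdot D_\G(f')g)$.

\smallskip
Let $\widetilde\Pi(\Lambda)$ be the groupoid obtained from $\bigsqcup\G$ by freely adjoining the other vertices and the edges of $\Lambda$. Its full subgroupoid $\Pi(\Lambda)$ on $E$ is an object of $\mathcal A_n(\G)$. A morphism $f$ induces a functor $f_*:\widetilde\Pi(\Lambda)\to\widetilde\Pi(\Lambda')$, which restricts to an isomorphism $\Pi(\Lambda)\to\Pi(\Lambda')$.

An element $g\in D_\G(\Lambda)$ defines an automorphism $\theta_g$ of $\widetilde\Pi(\Lambda)$ under $\bigsqcup\G$ by $\theta_g(h)=g_h^{-1}h\,g_{\bar h}$. Here $g_h=1$ if the origin of $h$ is not in $E$. We have $\theta_g\theta_{g'}=\theta_{gg'}$, and
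\begin{equation}\label{tw}
f_*\theta_g=\theta_{D_\G(f)g}\,f_*\qquad\text{on }\Pi(\Lambda).
\end{equation}
To check this, suppose that a vertex $v\neq e$ lies in the collapsed tree containing $e\in E$. Put $\eta_v=g_k$, where $k$ is the first edge of the geodesic from $e$ to $v$ in that tree. For all other vertices put $\eta_v=1$. For every edge $h$ from $v$ to $v'$, collapsed or not, the definitions give
$$\theta_{D_\G(f)g}f_*(h)=\eta_v^{-1}\cdot f_*\theta_g(h)\cdot\eta_{v'} .$$
The factors $\eta$ cancel along a path between vertices of $E$, which proves \eqref{tw}. We therefore have a functor
$$\Phi:\mathcal G_n(\G)\to\mathcal A_n(\G),\qquad \Lambda\mapsto\Pi(\Lambda),\quad (f,g)\mapsto\theta_gf_* .$$

For each $\Lambda$, choose an isomorphism between $\Pi(\Lambda)$ and $\Pi_n$ for the family of trivial groups, and extend it to all families by pushout. This turns $\Phi$ into a functor with values in the group $A_n(\G)$ which is strictly natural in $\G$.

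\subsection{The Guirardel--Levitt complex}

Suppose for a moment that the $G_e$ are finitely generated, non-trivial, freely indecomposable and not infinite cyclic. Put $P=P_n(\G)$. Consider the minimal simplicial $P$-trees without inversions, with trivial edge stabilizers, whose non-trivial vertex stabilizers are exactly the conjugates of the $G_e$, and whose other vertices have valence at least $3$. Let $\mathcal T$ be the category of these trees and of equivariant collapse maps.

There is at most one collapse map between two such trees. Indeed it is determined on the vertices with non-trivial stabilizer, and every other vertex is the median of three of these. So $\mathcal T$ is equivalent to a poset, whose realization is the spine of the outer space of $P$.

\medskip\noindent
{\bf Theorem of Guirardel and Levitt} \cite[\S4]{GL}. \emph{The category $\mathcal T$ is contractible.}

\begin{pr}\label{model}
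For every family $\G$, the functor $\Phi:\mathcal G_n(\G)\to\mathcal A_n(\G)$ is a weak equivalence.
\end{pr}

\begin{proof}
Let $\mathcal O(\G)$ be the comma category $\Phi\downarrow\Pi_n(\G)$. Its objects are the \emph{marked graphs} $(\Lambda,m)$, where $m:\Pi(\Lambda)\to\Pi_n(\G)$ is an isomorphism under $\bigsqcup\G$. By Quillen's Theorem~A \cite{Qui}, it suffices to show that $\mathcal O(\G)$ is contractible.

This category is functorial in $\G$ and commutes with filtered colimits, so we may assume the $G_e$ finitely generated. Contractibility passes to retracts, so we may then replace $G_e$ by $G_e\times\Z^2$. This group has non-trivial centre and is therefore freely indecomposable. We are now in the situation above, and we show that $\mathcal O(\G)$ is equivalent to $\mathcal T$.

Let $T\in\mathcal T$, and let $v_e$ be the vertex fixed by $G_e$. The quotient $\Lambda=T/P$ is an $E$-graph of rank $n$. A \emph{framing} of $T$ is a choice, for each $e$ and each $h\in S_e(\Lambda)$, of a lift $\tilde h$ with origin $v_e$. The group $D_\G(\Lambda)$ permutes the framings simply transitively.

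Given a framing, choose lifts of the other vertices of $\Lambda$. Every oriented edge $h$ then has a preferred lift $\tilde h$, starting at the chosen lift of its origin. There is a unique $p_h\in P$ taking the preferred lift of $\bar h$ to the reverse of $\tilde h$. By the structure theorem of Bass--Serre theory \cite[I.5.4]{Ser}, $h\mapsto p_h$ defines an isomorphism from $\widetilde\Pi(\Lambda)$ to the groupoid with the same objects in which every set of arrows is $P$. Its restriction to $E$ is a marking $m$, independent of the lifts of the vertices outside $E$. The Bass--Serre tree of a marked graph gives the inverse construction. So markings of $\Lambda$ correspond bijectively to isomorphism classes of framed trees over $\Lambda$.

Replacing each $\tilde h$ by $g_h^{-1}\tilde h$ replaces $p_h$ by $g_h^{-1}p_hg_{\bar h}$, and so replaces $m$ by $m\theta_g$. Next, let $T\to T'$ be a collapse lying over $f:\Lambda\to\Lambda'$. A framing of $T$ induces one of $T'$: lift the path which defines $f^\sharp h'$, beginning with the preferred lift of $f^\sharp h'$, and take the image of its last edge. The corresponding marking is $mf_*^{-1}$.

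Now suppose that $T'$ is itself framed, with marking $m'$. The induced framing differs from the given one by a unique $g\in D_\G(\Lambda')$, and then $m=m'\theta_gf_*$. Conversely, given $(f,g)$ satisfying this equation, collapsing $T$ along $f$ gives a framed tree with marking $m'\theta_g$. It is uniquely isomorphic to $T'$ with its framing changed by $g$. Thus collapses $T\to T'$ correspond bijectively to morphisms $(\Lambda,m)\to(\Lambda',m')$, compatibly with composition. This is the required equivalence.
\end{proof}

\subsection{Polynomiality}

\begin{pr}\label{BC}
Properties {\rm (B)} and {\rm (C)} hold.
\end{pr}

\begin{proof}
Proposition~\ref{model} and Thomason's theorem \cite{Tho} give a weak equivalence, natural in $\G$,
\begin{equation}\label{hc}
\underset{\Lambda\in\mathcal J_n(E)}{\mathrm{hocolim}}\ BD_\G(\Lambda)\ \simeq\ BA_n(\G).
\end{equation}
Hence there is a natural spectral sequence $H_p(\mathcal J_n(E);H_q(D_\G))\Rightarrow H_{p+q}(A_n(\G))$.

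When $G_o=F_M$, the space $BD_\G(\Lambda)$ is naturally equivalent to $(\bigvee_MS^1)^{S_o(\Lambda)}\times L$, where the CW complex $L$ does not depend on $M$. The cross effect at $M$ of its cellular chain complex is spanned by the product cells in which every circle of the wedge occurs. These have dimension at least $|M|$. So the cross effect at $M$ of $H_q(D_\G(\Lambda))$ vanishes for $q<|M|$, and the spectral sequence gives (B).

If $K_\bullet\to K$ is a weak equivalence, so is $|BK_\bullet|\to BK$. Geometric realization commutes with finite products and with homotopy colimits. By \eqref{hc}, the map $|BA_n\langle K_\bullet\rangle|\to BA_n\langle K\rangle$ is therefore a weak equivalence. The skeletal filtration gives (C).
\end{proof}

\subsection{Acyclicity of the complex of cuts}

\begin{pr}\label{A}
Property {\rm (A)} holds.
\end{pr}

\begin{proof}
We first reinterpret $C_p$. Define a functor
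$$\mathrm{gl}_p:\mathcal A_{n-p}(\G\sqcup Z_p)\to\mathcal A_n(\G)$$
by identifying the object $a_j$ with $b_j$ for each $j$, and then passing to the full subgroupoid on $E$. On the standard objects, with $y_j=t_{a_j}^{-1}t_{b_j}$, it induces the injection $\beta_p$. So the comma groupoid $\mathrm{gl}_p\downarrow\Pi_n(\G)$ is equivalent to the set $C_p$. In these terms, $d_j$ glues the $j$-th pair and renumbers the others.

For $\Lambda\in\mathcal J_n(E)$, let $U_p(\Lambda)$ be the set of sequences of $p$ oriented edges, with distinct underlying edges, whose removal leaves $\Lambda$ connected. Taking preimages of edges makes $U_p$ a contravariant functor. These sequences are the ordered independent sets of a matroid of rank $n$, namely the cographic matroid of $\Lambda$ with every element doubled. The independence complex of such a matroid is shellable \cite{Bjo}, hence Cohen--Macaulay of dimension $n-1$. The semi-simplicial set of its ordered simplices is then $(n-2)$-connected, by \cite[Proposition~2.14]{RWW}. Thus
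\begin{equation}\label{loc}
\Z[U_\bullet(\Lambda)]\text{ is exact in degrees }p\leq n-1 .
\end{equation}

Let $\mathcal O_p$ be the category of marked graphs equipped with an element of $U_p$. Cut the $j$-th chosen edge at its midpoint. Call $a_j$ the new leaf on its initial half and $b_j$ the new leaf on its terminal half. This identifies $\mathcal O_p$ with the comma category $(\mathrm{gl}_p\Phi|_{\mathcal L})\downarrow\Pi_n(\G)$, where $\mathcal L\subset\mathcal G_{n-p}(\G\sqcup Z_p)$ is the full subcategory of graphs in which all the vertices of $Z_p$ are leaves. Indeed, a morphism in $\mathcal L$ cannot collapse the edge at such a leaf: its other end would be a vertex of valence at least $3$, and the image would no longer be a leaf.

The inclusion of $\mathcal L$ has a right adjoint. It replaces each $z\in Z_p$ of valence at least $2$ by an unlabelled vertex, to which a new leaf labelled $z$ is attached; this does not change the group $D_\G$. A morphism from an object of $\mathcal L$ collapses the edge at $z$ exactly when $z$ has valence at least $2$ in the target, so it factors uniquely through this blow-up.

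By Proposition~\ref{model}, the restriction $\Phi|_{\mathcal L}$ is therefore a weak equivalence. Comma categories over a groupoid compute homotopy fibres, by Quillen's Theorem~B \cite{Qui}. So cutting gives weak equivalences $\mathcal O_p\to C_p$. They commute with the face maps, since forgetting the $j$-th edge amounts to gluing the $j$-th pair.

Finally, consider the double complex of chains on the nerves of the $\mathcal O_p$. Its term of bidegree $(p,q)$ is the sum of the groups $\Z[U_p(\Lambda_q)]$ over the chains $\Lambda_0\to\dots\to\Lambda_q$ in $\mathcal O(\G)$. By \eqref{loc}, the total complex has no homology in degrees at most $n-1$. Taking homology in the $q$ direction first shows that it is quasi-isomorphic to $\Z[C_\bullet]$.
\end{proof}

Theorem~\ref{key} and Propositions~\ref{BC} and~\ref{A} prove Theorem~\ref{t2}.

\subsection{The indecomposable factors}

Let $P$ and $X$ be as in Theorem~\ref{t1}, and put $\G=(G_1,\dots,G_k)$. By Kurosh's theorem \cite[I.5.5]{Ser}, the conjugates of the $G_e$ are exactly the non-trivial, freely indecomposable free factors of $P$ that are not infinite cyclic. So $\Aut(P)$ permutes them. In particular it acts on the quotient $F_n$ of $P$ by the subgroup they generate, which gives $\rho:\Aut(P)\to\Aut(F_n)$.

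Let $\mathcal K(P)$ be the groupoid whose objects are these conjugates, and in which an arrow $K\to K'$ is an element $g\in P$ with $g^{-1}Kg=K'$. Each $G_e$ is its own normalizer, and no two of them are conjugate. Hence the inclusion $j_0:\bigsqcup\G\to\mathcal K(P)$ is an equivalence, and $B\mathcal K(P)\simeq X$. The action of $\Aut(P)$ on $\mathcal K(P)$ defines a map
$$\omega:B\Aut(P)\to B\haut(X).$$
The map of Theorem~\ref{t1} is $(B\rho,\omega)$. In the next lemma, $o$ is a new base point carrying the trivial group.

\begin{lm}\label{fib}
The homotopy fibre of $\omega$ is $BA_n(\G\sqcup\{o\})$, and it maps to $B\Aut(P)$ by $(\varphi,(u_e))\mapsto\varphi$. If $k,n\geq 1$, then $\omega$ factors through $B\Out(P)$. The map $B\Aut(P)\to B\Out(P)$ then induces on homotopy fibres the restriction $A_n(\G\sqcup\{o\})\to A_n(\G)$.
\end{lm}

\begin{proof}
The space of homotopy equivalences between the classifying spaces of two groupoids is modelled by the groupoid of equivalences and natural isomorphisms between them. So the fibre of $\omega$ is the classifying space of the following groupoid. Its objects are the equivalences $j:\bigsqcup\G\to\mathcal K(P)$. A morphism $j\to j'$ is an element $\varphi\in\Aut(P)$ together with a natural isomorphism $j'\Rightarrow\varphi j$.

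Up to natural isomorphism, an object $j$ is given by a permutation $e\mapsto e'$ and isomorphisms $G_e\to G_{e'}$. These extend to an automorphism of $P$, so the groupoid is connected. An automorphism of $j_0$ is a pair $(\varphi,(u_e))$ with $\varphi(g)=u_e^{-1}gu_e$ for $g\in G_e$, and composition is the product of $A_n(\G\sqcup\{o\})$. This proves the first assertion.

The inner automorphism $c_g:x\mapsto g^{-1}xg$ acts on $\mathcal K(P)$ by a functor which is isomorphic to the identity, by the natural isomorphism with all components equal to $g$. Thus $\mathcal K$ is a $2$-functor on groups, isomorphisms and conjugating elements. If $k,n\geq 1$, then $P$ has trivial centre, so the component of $P$ in this $2$-groupoid is a model of $B\Out(P)$. This gives the factorization.

The new homotopy fibre is the classifying space of the quotient of $A_n(\G\sqcup\{o\})$ by the subgroup of pairs $(c_g,(g)_e)$. These are the automorphisms of $\Pi_n(\G\sqcup\{o\})$ that fix every arrow between objects other than $o$. The quotient is therefore $A_n(\G)$.
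\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t1}]
Regard $(B\rho,\omega)$ as a map of fibrations over $B\haut(X)$. By Lemma~\ref{fib}, on fibres it is induced by $\rho:A_n(\G\sqcup\{o\})\to\Aut(F_n)$.

Let $n\geq 2i+1$. This map of fibres is an isomorphism on $H_q$ for $q\leq i$, by Theorem~\ref{t2}. It is surjective on every $H_q$, since $\rho$ is split. So its relative homology vanishes in degrees at most $i+1$. By the relative Serre spectral sequence, the same holds for $(B\rho,\omega)$, which is thus an isomorphism on $H_i$.

The second assertion follows from Galatius's theorem, the homological stability of the symmetric groups and the K\"unneth formula. For the third, apply the same fibration argument to $B\Aut(P)\to B\Out(P)$. The map on fibres is split surjective by Lemma~\ref{fib}, and it is an isomorphism on $H_q$ for $n\geq 2q$ by Proposition~\ref{points}.
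\end{proof}

\begin{proof}[Proof of Corollary~\ref{c3}]
Let $K\in\mathcal I$ and $W=B\haut(BK)$. For a disjoint union of $N$ copies of $BK$, the space $B\haut$ is the homotopy orbit space $(W^N)_{h\Sy_N}$. Its $i$-th homology group is independent of $N\geq 2i+2$: this is stability for wreath products \cite[Theorem~D]{RWW}, applied to a group whose classifying space has the homology of $W$ \cite{KT}. By the Barratt--Priddy--Quillen--Segal theorem \cite{Seg}, the stable value is $H_i(Q_0(W_+))$.

In $G^{*n}$, the group $\Z$ and each member of $I$ occur at least $n$ times as factors. Theorem~\ref{t1} and the K\"unneth formula now give (1).

For (2), the functor $\mathcal K$ takes free products to disjoint unions: the natural functor $\mathcal K(P)\sqcup\mathcal K(P')\to\mathcal K(P*P')$ is an equivalence. Passing to the free quotient also preserves free products. So the maps $(B\rho,\omega)$ assemble into a map of $E_\infty$-spaces
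$$\bigsqcup_{[P]}B\Aut(P)\longrightarrow\Big(\bigsqcup_nB\Aut(F_n)\Big)\times\bigsqcup_N\Big(\big(\textstyle\bigsqcup_{K\in\mathcal I}B\haut(BK)\big)^N\Big)_{h\Sy_N},$$
where $[P]$ runs over the isomorphism classes of finitely generated groups. It is bijective on components, by the existence and uniqueness of Grushko decompositions. By Theorem~\ref{t1}, it induces an isomorphism in homology once the class of $\Z$ is inverted.

The group completion theorem \cite{MS} then shows that it induces a homology isomorphism, hence an equivalence, of group completions. The two factors on the right complete to $Q(S^0)$ by \cite{Gal}, and to $Q\big((\bigsqcup_KB\haut(BK))_+\big)$ by \cite{Seg}.
\end{proof}

\begin{ex}
Let $n\geq 2i+2$.
\begin{enumerate}
\item If all the $G_e$ are finite, then $B\haut(X)$ has finite homotopy groups, so $H_i(\Aut(P);\Q)=0$ for $i>0$. For instance, $H_i(\Aut(\Z/2*F_n))\simeq H_i(B\Sy_\infty\times K(\Z/2,2))$.
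\item If $G$ is the fundamental group of a closed orientable surface of genus at least $2$, then $H_i(\Aut(G*F_n))$ is the $i$-th homology group of the product of $\Sy_\infty$ with the extended mapping class group of the surface.
\item For $G=\Z^2$, the space $B\haut(BG)$ fibres over $B\mathrm{GL}_2(\Z)$ with fibre $K(\Z^2,2)$. So $H^i(\Aut(\Z^2*F_n);\Q)$ vanishes for even $i>0$, and equals $H^1(\mathrm{GL}_2(\Z);\mathrm{Sym}^m\Q^2)$ for $i=2m+1$. By the Eichler--Shimura isomorphism, the dimension of the latter is that of the space of cusp forms of weight $m+2$ for $\mathrm{SL}_2(\Z)$. The first stable rational class of positive degree lies in degree $21$.
\end{enumerate}
\end{ex}

\end{document}
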